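\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\tends}{\rightsquigarrow}
\renewcommand{\Im}{\operatorname{Im}}

\title{Double-dimer connections between interior nodes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the scaling limit of the double-dimer partition functions with
nodes in the interior of a Temperleyan domain, where each node may emit
any number of chains. For every way in which the chains and loops can
connect and surround the nodes, the partition function, divided by an
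explicit power of the mesh~$\delta$, converges to a conformally
covariant function. This function is given by a convergent series of
contour integrals and is positive almost everywhere. In particular, the
pairing of any number of interior monomers has a conformally invariant
limit law, and $\delta^{-n/2}$ times the probability that $n$ given
edges lie on one loop has a conformally covariant limit. The proof
inverts a triangular matrix which extends the one that Kenyon and
Wilson used for boundary nodes.
\end{abstract}

\section{Introduction}

Let $G$ be a finite subgraph of $\Z^2$ in which some vertices are
marked. A \textbf{configuration} is a multiset of edges that covers
each marked vertex once and every other vertex twice. It is made of
doubled edges, loops, and \textbf{chains} that join the marked vertices
in pairs, and its weight is $2^{\#\text{loops}}$. We refer to chains
and loops together as \textbf{strands}. With no marked vertices, these
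weights give the law of the union of two independent uniform dimer
covers. When the marked vertices lie on the outer face, Kenyon and
Wilson computed the probability of each pairing \cite{KW1,KW2}. Here
they lie in the interior, in clusters.

A vertex is black if the sum of its coordinates is even, and white
otherwise. A black vertex is \textbf{even} or \textbf{odd} according to
the parity of its coordinates. Consider the staircase $v_{2j}=(j,j)$,
$v_{2j+1}=(j+1,j)$. A \textbf{node} of shape $(a,a')$ is a translate,
by an element of $2\Z^2$, of the union of
\[
A=\{v_0,v_2,\dots,v_{2a-2}\}\quad\text{and}\quad
A'=\{v_1,v_3,\dots,v_{2a'-1}\}.
\]
It has $a$ black and $a'$ white vertices, so that $k=a+a'$ chain ends
leave it. Its \textbf{base face} is the corresponding translate of
$[0,1]\times[-1,0]$. Shapes $(1,0)$ and $(0,1)$ are monomers, shape
$(1,1)$ is the pair of ends of an edge, and the empty shape $(0,0)$
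just marks the base face. We take $n$ nodes of shapes $(a_i,a_i')$,
with $\sum a_i=\sum a_i'$, and mark all their vertices.

Contract the convex hull of each nonempty node to a point. A loop is
\textbf{trivial} if it surrounds at most one node. A chain is trivial
if it returns to its own node and surrounds no other node. The
\textbf{type} of a configuration without trivial chains is the isotopy
class, relative to the nodes, of its chains and nontrivial loops. Let
$Z_\Gamma$ be the total weight of the configurations of type~$\Gamma$,
and let $Z$ be the number of dimer covers of~$G$.

Let $\Omega$ be a Jordan domain which, near a horizontal open segment
$I$ of its boundary, is the half-plane above~$I$. Let
$\phi:\Omega\to\HH$ be a conformal map that sends a point $r\in I$
to~$\infty$. Let $\Omega_\delta$ be Jordan domains made of squares of
side $2\delta$ centered on $2\delta\Z^2$, whose boundaries converge to
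$\partial\Omega$ as curves and are straight along~$I$. The
\textbf{root} $\rho$ is an even vertex in $\Omega_\delta$ next to the
boundary, tending to~$r$. The \textbf{Temperleyan graph} $G$ consists
of the vertices of $\delta\Z^2$ in the open set $\Omega_\delta$ other
than~$\rho$. We let the nodes tend to distinct points
$z_1,\dots,z_n\in\Omega$, and write
\[
\zeta_i=\phi(z_i),\qquad
\Delta_i=\frac{a_i^2+a_i'^2}{4}=\frac{k_i^2+(a_i-a_i')^2}{8}.
\]
Types are carried from one domain to another by conformal maps.

\begin{theorem}\label{main}
There are constants $C_q>0$ for $q\in\Z$, and functions $F_\Gamma$ of
$n$ distinct points of\/ $\HH$ that depend only on the shapes and the
type, with the following properties.
\begin{enumerate}
\item[(i)] As $\delta\to0$,
\[
\sum_\Gamma\left|\,\delta^{-\sum\Delta_i}\frac{Z_\Gamma}{Z^2}
-F_\Gamma(\zeta_1,\dots,\zeta_n)\prod_{i=1}^n
C_{a_i}C_{-a_i'}\,|\phi'(z_i)|^{\Delta_i-(a_i-a_i')/2}\right|\to0 .
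\]
\item[(ii)] For each M\"obius automorphism $g$ of\/ $\HH$ we have
$F_{g\Gamma}(g\zeta)\prod_i|g'(\zeta_i)|^{\Delta_i}=F_\Gamma(\zeta)$.
\item[(iii)] As the points move and carry $\Gamma$ with them,
$F_\Gamma$ is the absolute value of a real-analytic function that is
not identically zero. Thus $F_\Gamma>0$ outside a closed set of measure
zero.
\end{enumerate}
\end{theorem}

The formula for $F_\Gamma$ is \eqref{F} below. Two special cases are
these.

\begin{corollary}\label{pairing}
Let the nodes be monomers, and superpose uniform dimer covers of $G$
and of $G$ without the nodes. The law of the pairing of the nodes
converges, and the limit is a conformal invariant of
$(\Omega,z_1,\dots,z_n)$.
\end{corollary}

\begin{corollary}\label{loops}
Let $e_1,\dots,e_n$ be translates of the edge $v_0v_1$ by $2\Z^2$,
tending to $z_1,\dots,z_n$. Let $\pi$ be a partition of these edges
with no singletons, and let $\Pr(\pi)$ be the probability that the
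loops of two independent uniform dimer covers of $G$ contain the edges
and partition them according to~$\pi$. Then $\delta^{-n/2}\Pr(\pi)$
converges. The limit is conformally covariant with exponent $1/2$ at
each point, and is positive almost everywhere.
\end{corollary}

When all the nodes are empty, the convergence in Theorem~\ref{main} is
due to Kenyon \cite{K14}, Dub\'edat \cite{D19}, and Basok and Chelkak
\cite{BC}. The loops have since been shown to converge as curves to
$\mathrm{CLE}_4$ (see \cite{OAI,Li} and the references in \cite{Li}).
That does not determine the probabilities in Corollary~\ref{loops},
which tend to zero, and it does not cover graphs with interior
monomers. Correlation functions indexed by connection patterns, with
exponent $k^2/8$ at a point with $k$ legs when the loop weight is~$2$,
are predicted by the conformal field theory of loop models
\cite{GJNRS}. The extra term in $\Delta_i$ comes from the excess of one
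color. For percolation, conformal covariance of connection
probabilities was proved by Camia \cite{Cam}.

\subsection{Types and chord diagrams}

Join $I$ to the points $z_i$ by disjoint \textbf{rays} $\gamma_i$, so
that the images of their feet under $\phi$ increase with~$i$. Surround
$\gamma_i$ by a \textbf{crosscut} $\beta_i$ that runs clockwise from
$I$ to $I$ and cuts off a region~$D_i$. The closures of these regions
should be disjoint and should avoid~$r$. We make all these paths out of
finitely many horizontal and vertical segments and approximate them by
dual lattice paths, with $\gamma_i$ entering the base face from below.

Suppose the strands cross $\gamma_i$ at $\nu_i$ points. Cutting along
the rays gives a disk in which the $i$th ray and node contribute a
\textbf{block} of $d_i=k_i+2\nu_i$ consecutive boundary points. A
\textbf{diagram} is a vector $\nu\in\Z_{\ge0}^n$ together with a
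noncrossing pairing of these points that has no chord within a block.
Gluing the rays back turns a diagram into a system of strands. We draw
it so that a chord between blocks $i$ and $j$ crosses $\beta_i$ and
$\beta_j$ once each and meets no other crosscut.

An \textbf{orientation} of a system of strands directs each chain end
away from its node. The direction may reverse only at a crossing with a
ray, where it must have a \textbf{source}, or at a crossing with a
crosscut, where it must have a \textbf{sink}. A source at the $j$th
crossing on $\gamma_i$, counted from the foot, has weight $(-1)^jc_i$.
A sink on $\beta_i$ has weight $(-1)^js_i$, where now the crossings are
counted along $\beta_1,\dots,\beta_n$ in turn. Let $f$ be the sum over
orientations of the product of these weights. For four monomers, three
of the diagrams are as follows.
\begin{center}
\begin{tabular}{|c|c|c|c|}
\hline
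pairing & $\nu$ & $f$ & $\mu$\\ \hline
$12|34$ & $0000$ & $(s_2-s_1)(s_4-s_3)$ & $s_2s_4$\\
$14|23$ & $0000$ & $(s_4-s_1)(s_2-s_3)$ & $s_3s_4$\\
$13|24$ & $0100$ &
$(s_4-s_2)\,[\,c_2(s_2-s_1)(s_3-s_2)+2s_2-s_1-s_3\,]$ & $c_2s_2s_3s_4$\\
\hline
\end{tabular}
\end{center}
These polynomials are variants of the trace functions of laminations
\cite{FG} and of their analogues for arcs \cite{RY}.

Give $c_i$ grade $1$ and $s_i$ grade~$i$. A diagram $\Gamma$ has a
unique orientation of highest grade: each crossing with a ray is a
source, and each chord has a sink next to its right end. Its weight is
$\pm\mu_\Gamma$, where
\[
\mu_\Gamma=\prod_i c_i^{\nu_i}s_i^{\alpha_i}
\]
and $\alpha_i$ is the number of right ends in block~$i$. Within a block
the right ends precede the left ends, so $\mu_\Gamma$
determines~$\Gamma$. We write $|\Gamma|$ for its grade, and
$\ell(\Gamma)\le|\Gamma|$ for the number of loops of~$\Gamma$.

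\begin{lemma}\label{types}
Types are in bijection with diagrams. A configuration of type $\Gamma$
with $t$ trivial loops has $f=2^tf_\Gamma$, and a configuration with a
trivial chain has $f=0$.
\end{lemma}

\begin{proof}
Isotopic systems differ by moves of two kinds: making or removing a
bigon between a strand and a ray or crosscut, and swinging a chain end
across the ray of its own node. Neither changes~$f$. At most one corner
of a bigon can be a reversal, the two choices have opposite signs, and
the other crossings keep their parities. The crossing made by a swing
is the last on its ray, and it cannot be a source because the node is
one.

A trivial chain can be moved so that it crosses nothing, and then it
has no orientation. If there are no trivial chains, a trivial loop can
be moved so that it crosses nothing or only the tip of one ray, and
then it has two orientations, both of weight~$1$.

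Now draw a type with as few crossings as possible. No piece of a strand
between consecutive crossings or ends can have both its endpoints on
one crosscut or in one block, since an innermost such piece would be
trivial or could be removed by a move. So the drawing is a diagram.
Finally, $\mu_\Gamma$ has coefficient $\pm1$ and determines~$\Gamma$.
Hence a diagram has no trivial strands, and different diagrams are not
isotopic.
\end{proof}

\subsection{The coefficient matrix and its inverse}

Let $M_{\Gamma,\Gamma'}=[\mu_\Gamma]f_{\Gamma'}$ be the coefficient of
$\mu_\Gamma$ in $f_{\Gamma'}$. When all $k_i=1$, the part of $M$ with
$\nu=0$ is, up to signs, the matrix that Kenyon and Wilson inverted by
means of Dyck tilings \cite{KW2}. Our matrix is infinite, and what we
need is a bound on its inverse. Let $h_i(\Gamma)$ be the number of
chords from the first $i$ blocks to the others. Write
$\Gamma\preceq\Gamma'$ if $\nu\le\nu'$ in each coordinate and, in case
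$\nu=\nu'$, also $h_i(\Gamma)\le h_i(\Gamma')$ for all~$i$.

\begin{lemma}\label{inverse}
The matrices $M$ and $M^{-1}$ are upper triangular for $\preceq$, with
diagonal entries $\pm1$, and
$\sum_\Gamma|M^{-1}_{\Gamma,\Gamma'}|\le(6|\Gamma'|+1)^{|\Gamma'|}$.
Nonzero entries off the diagonal have $|\Gamma|<|\Gamma'|$.
\end{lemma}

\begin{proof}
The degree of $f_{\Gamma'}$ in $c_i$ is $\nu_i'$, and the coefficient
of $c^{\nu'}$ is $\pm\prod(s_j-s_i)$, with a factor for each chord.
Every monomial of this product has degree in $s_1,\dots,s_i$ at least
the number of chords within the first $i$ blocks. This gives
triangularity.

An orientation of $\Gamma'$ is described by its state on each chord and
at each crossing with a ray. There are at most $|\Gamma'|$ such places.
Each has at most three states besides the highest one, and each of
these lowers the grade. So at most $(3|\Gamma'|)^j$ orientations have
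grade $|\Gamma'|-j$. Expand $M^{-1}$ in powers of the off-diagonal part
of~$M$. Since $j$ has at most $2^j$ compositions, the rows with
$|\Gamma|=|\Gamma'|-j$ contribute at most $(6|\Gamma'|)^j$ to the
column sum.
\end{proof}

\section{A generating function for the types}

Let $K(w,b)=b-w\in\{\pm1,\pm\ii\}$, in lattice units, be the Kasteleyn
matrix of~$G$. Take anticommuting variables $\psi_b$ and $\chi_w$ at
the black and white vertices. Let $\langle\,\cdot\,\rangle$ be the
normalized Berezin integral against $\exp\sum K(w,b)\chi_w\psi_b$, so
that $\langle\chi_w\psi_b\rangle=K^{-1}(b,w)$. We call these variables
red, and take an independent blue copy $\psi',\chi'$. The \textbf{flux}
through a dual path $\gamma$ is
\[
J_\gamma(\chi,\psi)=\sum_{wb\text{ crossing }\gamma}\pm K(w,b)\,\chi_w\psi_b ,
\]
with the sign $+$ when $b$ is on the left.

At a node with ray $\gamma$, let
$T=\exp\bigl(-2\sum K(w,b)\chi_w\psi_b\bigr)$, summed over the edges
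that cross~$\gamma$. Inserting $T$ changes the sign of $K$ on those
edges. Put
\[
V_a=T^a\prod_{b\in A}\psi_b,\qquad V_{-a'}=T^{a'}\prod_{w\in A'}\chi_w .
\]
Let $\tilde J_i$ be $J_{\gamma_i}(\chi',\psi)$ with an extra factor
$(-1)^{k_i}$ in the terms that have $b$ on the right. Define $O_i$ by
making the substitution
\begin{equation}\label{subst}
\psi\mapsto\psi+s_i\psi',\qquad \chi'\mapsto\chi'-s_i\chi
\end{equation}
in $V_{a_i}V'_{-a_i'}\exp(c_i\tilde J_i)$, where $V'$ is formed from
the blue variables. Set
$\tau_\delta(c,s)=\langle O_1\cdots O_n\rangle$. For empty nodes the
next theorem is a case of Kenyon's formula for $\mathrm{SL}_2$
connections \cite{K14}.

\begin{theorem}\label{gen}
After changing the signs of some of the $c_i$ and $s_i$, in a way that
depends only on the shapes, we have
\[
\tau_\delta=\eta\sum_\Gamma 2^{-\ell(\Gamma)}\frac{Z_\Gamma}{Z^2}\,f_\Gamma
\]
for a constant $\eta$ of modulus~$1$.
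\end{theorem}

After the proof we take these signs to be built into~$O_i$. We use the
following form of Kasteleyn's theorem. Join all the vertices of $G$ to
$\partial\Omega_\delta$ by disjoint curves, called \textbf{strings},
and order the vertices by the feet of their strings, counterclockwise
from the root. For an edge $xy$ let $\sigma(xy)=(-1)^t$, where $t$ is
the number of vertices between $x$ and $y$ plus the number of crossings
of the edge with strings of vertices other than $x$ and~$y$.

\begin{lemma}\label{comb}
The variables $\psi,\chi$ can be multiplied by numbers of modulus $1$
to give variables $\theta_x$ with
$K(w,b)\chi_w\psi_b=\sigma(xy)\theta_x\theta_y$ on each edge
$\{w,b\}=\{x<y\}$. Write $\theta_X$ for the ordered product over~$X$.
If $P$ is a dimer cover of $G\setminus X$ that has $t$ crossings with
the strings of $X$, then
\[
\theta_X\prod_{\{x<y\}\in P}\sigma(xy)\theta_x\theta_y=(-1)^t\,\theta_G .
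\]
\end{lemma}

\begin{proof}
Sorting the left side gives a sign for each vertex of $X$ lying between
the ends of an edge of $P$, and a sign for each interlaced pair of
edges of~$P$. The first part of $\sigma$ cancels the signs of the first
kind, since any two edges of $P$ contribute an even number to it.
Extend each edge of $P$ by its two strings. Two of these curves cross
an odd number of times exactly when their ends interlace, so the
crossings with strings of matched vertices cancel the signs of the
second kind. This proves the identity.

In particular, the two dimer covers of a square face give the same
product of terms $\sigma\theta\theta$. The same is true of the terms
$K\chi\psi$. As the faces generate the cycles of $G$, the two systems
of terms differ by a rescaling of the variables.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{gen}]
The substitution \eqref{subst} has Jacobian $1$ and preserves
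$\chi_w\psi_b+\chi'_w\psi'_b$. Undoing it at the vertices of $D_i$
therefore affects only the edges across~$\beta_i$, and gives
\[
\tau_\delta=\Big\langle\prod_i V_{a_i}V'_{-a_i'}
\exp\big(c_i\tilde J_i\pm s_iJ_{\beta_i}(\chi,\psi')\big)\Big\rangle .
\]
A term of the expansion consists of a set $E$ of edges taken from these
exponentials, together with red and blue dimer covers of the vertices
whose red and blue variables are still unused. Their union is a
configuration. Direct blue dimers from black to white and red dimers
from white to black. Then the marked vertices and the edges of $E$ on
rays are sources, and the edges of $E$ on crosscuts are sinks. In this
way the terms correspond to the configurations with an orientation. It
remains to find their signs.

Along each ray or crosscut, run the strings of the two ends of its
$j$th edge back along the path, across the earlier edges. The left ends
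then come in increasing order, followed by the right ends in decreasing
order, and $\sigma=1$ on these edges. Run the strings of $A$ along the
upper side of its diagonal and those of $A'$ along the lower side of
its diagonal, into the base face, and down the middle of the ray. Apart
from the edges across the ray, the strings of $A$ cross only edges
incident to $A$, and similarly for~$A'$.

Apply Lemma~\ref{comb} to each color. The crossings with strings of the
nodes cancel the signs from $T$ and~$T'$. An edge $e\in E$ gives a sign
for each dimer across its path before~$e$.

We must also sort the inserted variables, red before blue. Each
$e\in E$ inserts a product $\theta\theta'$, with one variable at each
end. Two such edges on different paths give a sign $-1$. Two on the
same path give $+1$, because there is one more inversion. An edge on
$\gamma_i$ and the $i$th node give $(-1)^{k_i}$ if the black end is on
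the left and $+1$ if not, and the extra factor in $\tilde J_i$ makes
these equal. All other signs are constant, or depend only on the path
that an edge of $E$ lies on, and these last are absorbed into $c_i$
and~$s_i$. What remains is
\[
(-1)^{\binom{|E|}2}\prod_{\text{paths }\gamma}(-1)^{\binom{|E\cap\gamma|}2}.
\]
If $E$ has $u$ sources then it has $u+\sum a_i$ sinks, so the first
factor is a constant times $(-1)^u$, which is also absorbed. The second
factor gives each $e\in E$ a sign for each earlier edge of $E$ on its
path. Altogether $e$ has a sign for each earlier crossing of its path
by a strand. Since the number of crossings of $\beta_i$ has the parity
of $k_i$, this agrees with the definition of~$f$, up to the signs of
$c_i$ and~$s_i$. Now use Lemma~\ref{types}.
\end{proof}

Inverting $M$, we obtain the exact formula
\begin{equation}\label{exact}
\frac{Z_\Gamma}{Z^2}=2^{\ell(\Gamma)}\Big|\sum_{\Gamma'}
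M^{-1}_{\Gamma,\Gamma'}\,[\mu_{\Gamma'}]\tau_\delta\Big| .
\end{equation}

\section{The scaling limit}

For a vertex $u$ let $\eps_u=\pm1$ according as its second coordinate
is even or odd. For a function $f$ on black vertices or $g$ on white
vertices, and a holomorphic function $F$, we write $f\tends F$ or
$g\tends F$ to mean that, locally uniformly,
\begin{align*}
f(b)&=F(\phi(b))+\eps_bF(\overline{\phi(b)})+o(1),\\
\tfrac{2\pi}{\delta}\,g(w)&=\phi'(w)F(\phi(w))
+\eps_w\overline{\phi'(w)}F(\overline{\phi(w)})+o(1).
\end{align*}
For functions of several vertices we apply these rules in each
variable, and use the letters $x$ and $y$ for black and white
arguments. In this notation Kenyon's theorem \cite{K00} says that
$K^{-1}\tends1/(x-y)$ off the diagonal. All difference quotients within
a parity class also converge, and by reflection this holds up to
$I\setminus\{r\}$.

Suppose that $f=f^++\eps f^-+o(1)$ and $g=g^++\eps g^-+o(1)$ along one
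of our paths, with $f^\pm,g^\pm$ continuous. On a rightward segment
each edge contributes $\ii gf$ to the flux, and its ends have
opposite~$\eps$. On an upward segment each edge contributes $-gf$, and
its ends have equal~$\eps$. The mixed terms alternate in sign, so
\begin{equation}\label{flux}
\delta J_\gamma(g,f)\to \ii\int_\gamma (g^+f^+\,du-g^-f^-\,d\bar u).
\end{equation}
In particular, if $f\tends F$ and $g\tends H$, then
$J_\gamma(g,f)\to\frac{\ii}{2\pi}\int_{\hat\gamma}FH\,dt$, where
$\hat\gamma$ is $\phi(\gamma)$ together with its reversed mirror image.
The contour $\hat\gamma_i$ runs from $\bar\zeta_i$ to $\zeta_i$, and
$\hat\beta_i$ is a closed contour around it.

\subsection{One node}

In this subsection we work with one color and one node $V_q$, $q\in\Z$,
at the point~$z$. Let $\zeta=\phi(z)$ and
$p(t)=(t-\zeta)(t-\bar\zeta)$, with $p^{1/2}$ cut along~$\hat\gamma$.
For $l$ black and $l+q$ white arguments, define
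\[
\Phi_q(x;y)=\prod_j p(x_j)^{q/2}\prod_j p(y_j)^{-q/2}\;
\frac{\prod_{j<j'}(x_j-x_{j'})\prod_{j<j'}(y_j-y_{j'})}{\prod_{j,j'}(x_j-y_{j'})}.
\]
Let $Y$ be a product of $l$ black and $l+q$ white variables. We allow
white variables on the crosscut of this node and black ones on the
other crosscuts. We also allow variables on the ray, all black if
$q>0$, all white if $q<0$, and all of one color if $q=0$.

\begin{lemma}\label{one}
We have $\langle V_qY\rangle=\lambda_qD(Y)$, where $\lambda_q$ does not
depend on $Y$,
\[
|\lambda_q|\sim C_q\,(\delta|\phi'(z)|)^{q^2/4-q/2}(\Im\zeta)^{q^2/4},
\qquad D(Y)\tends\pm\Phi_q .
\]
Here $C_q>0$ depends only on $q$, and the sign only on $q$ and the
sequence of colors in~$Y$.

Moreover $D(Y)$ is a determinant with a row for each black variable, a
column for each white variable, and a bounded number of others. There
are no other columns if $q\ge0$, and there is at most one other row if
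$q\le0$. Divide the columns of the white variables by $\delta$, and the
row or column of a ray variable at distance $t$ from $z$ by
$t^{\kappa-1}$, for a suitable constant $\kappa>0$. Then the entries
are bounded uniformly in $\delta$, as are their difference quotients of
each order in a crosscut variable.
\end{lemma}

For odd $q$ we need a lattice version of $w^{-1/2}$. It comes from an
integral of discrete exponentials, as in \cite{K02,D15}. Let $K^-$ be
the Kasteleyn matrix of $\Z^2$ with its sign changed on the staircase
edges $v_0v_{-1},v_{-1}v_{-2},\dots$. Near the node this is gauge
equivalent to changing the signs across the ray.

\begin{lemma}\label{Q}
There is a function $Q$ on the white vertices of $\Z^2$ such that
$QK^-$ vanishes except at $v_0$, and $Q(w)\sim Cw^{-1/2}$ as
$w\to\infty$, with $C\ne0$.
\end{lemma}

\begin{proof}
For $w=(w_1,w_2)$ put $j=(w_1+w_2-1)/2$ and $l=(w_1-w_2-1)/2$, and let
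\[
Q(w)=\int_{-1}^1\xi^{\,j}\Big(\frac{1-\ii\xi}{\xi-\ii}\Big)^{l}
\Big(\frac{1+\xi}{1-\xi}\Big)^{1/2}\frac{d\xi}{\xi-\ii}.
\]
The path is the lower unit semicircle if $l\ge0$ and the upper one if
$l<0$, and the square root is cut along $\R\setminus(-1,1)$. The
integrand is annihilated by $K$, which gives the equation at black
vertices off the diagonal. At $v_2,v_4,\dots$ the four neighbors have
$j\ge0$, and both paths can be moved to $[-1,1]$. At
$v_{-2},v_{-4},\dots$ they have $j<0$, and both paths can be moved onto
the cut, where the square roots have opposite signs. By Laplace's
method the endpoint $\xi=1$ contributes a nonzero multiple of
$(l+\ii j)^{-1/2}(1+o(1))$ and the endpoint $\xi=-1$ contributes
$O(|w|^{-3/2})$. Finally $l+\ii j=(1+\ii)w/2+O(1)$.
\end{proof}

The function $\eps\bar Q$ satisfies the same equations. Translating
these two functions by $v_1$ gives two functions on black vertices that
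$K^-$ annihilates except at~$v_1$.

\begin{proof}[Proof of Lemma~\ref{one}]
\emph{Removing the sign change.} Suppose $q$ is odd. Restore the root
$\rho$, delete $v_0$, and change the signs across the ray. The
resulting matrix $L$ is a Kasteleyn matrix of its graph. If $X$ does
not involve $\psi_{v_0}$, then integrating out this variable gives
\begin{equation}\label{toL}
\langle T\psi_{v_0}X\rangle=\pm\frac{\det L}{\det K}\langle\psi_\rho X\rangle_L,
\qquad
\langle TX\rangle=\pm\frac{\det L}{\det K}\langle\psi_\rho\,(\chi K)(v_0)\,X\rangle_L .
\end{equation}

Let $\Lambda$ be the Dirichlet Laplacian on the odd vertices, and
$\Lambda^-$ the same with monodromy $-1$ around~$v_0$. Temperley's
bijection gives $|\det K|=\det\Lambda$. It maps the dimer covers
counted by $L$ to spanning subgraphs in which each component is a tree
attached to the boundary or has one cycle, which surrounds~$v_0$. A
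subgraph with $j$ cycles arises $4^j$ times, since its $j$ cycles and
the $j$ dual cycles can be directed freely. So
$|\det L|=\det\Lambda^-$, by Forman's formula \cite{For}.

Now $\det\Lambda^-/\det\Lambda=e^{2\mathfrak m}$, where $\mathfrak m$
is the random walk loop measure of the loops with odd winding number
about~$v_0$. Bene\v s, Lawler, and Viklund \cite[Theorem~1.4]{BLV}
proved that for a simply connected lattice domain $e^{2\mathfrak m}$ is
asymptotic to a positive universal constant times the fourth root of
the conformal radius in lattice units. Hence
\begin{equation}\label{blv}
\Big|\frac{\det L}{\det K}\Big|\sim C\Big(\frac{\Im\zeta}{\delta|\phi'(z)|}\Big)^{1/4}.
\end{equation}

\emph{The inverse of $L$.} Extend $L^{-1}(\cdot,w)$ by zero at~$v_0$.
On the odd vertices it is, up to a phase, the difference across $w$ of
the Green's function of~$\Lambda^-$. On the even vertices it is the
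harmonic conjugate, whose additive constant is fixed by the change of
sign around~$z$. The Green's function of $\Lambda^-$ is dominated by
that of~$\Lambda$. So by the usual compactness of discrete harmonic
functions it converges, with its difference quotients, to the unique
continuous Green's function that is bounded near $z$ and changes sign
around~$z$. Therefore
\[
L^{-1}\tends\Big(\frac{p(x)}{p(y)}\Big)^{1/2}\frac1{x-y},
\]
since this kernel has the right pole, boundary values and behavior
at~$z$. By reflection the convergence holds up to $I\setminus\{r\}$,
and also at $b=\rho$, which corresponds to $x=\infty$.

If $w$ is on a crosscut, the maximum principle gives
$L^{-1}(b,w)=O(\delta)$ for all $b$ near~$z$. If $b$ is on a crosscut
or is the root, then near $z$ the function $L^{-1}(b,\cdot)$ is, up to
phases, the gradient of a bounded harmonic function on the odd vertices
that changes sign around~$v_0$. Such a function is $O(t^\kappa)$ at
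distance $t$ from $z$, because random walks started at the two lifts of
a point can be made to meet in each dyadic annulus with probability
bounded below. So $L^{-1}(b,w)=O(\delta t^{\kappa-1})$.

\emph{Fusing the vertices of the node.} Write $q=e\pm2m$ with
$e\in\{0,1\}$ and $m\ge0$. Let $S=K^{-1}$ if $e=0$ and $S=L^{-1}$ if
$e=1$. By \eqref{toL} and Wick's theorem, we have a determinant of
values of $S$, bordered by $2m$ linear functionals at the node, and by
the row of $\rho$ if $e=1$. The functionals act on the black argument
for the upper sign, and on the white argument for the lower sign. We
claim that their span has a fixed basis which, after rescaling, tends
to the first $m$ coefficients of the expansions at $z$ of the
holomorphic and antiholomorphic parts.

If $e=0$, the node has $m$ equally spaced vertices of each parity, and
we take their differences of orders $0,\dots,m-1$.

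If $q=1+2m$, the translates of $Q$ and $\eps\bar Q$ by
$v_0,v_4,\dots,v_{4m}$ are annihilated by $K^-$ outside~$A$. Let $g$ be
one of their differences of order $j$, where $1\le j\le m$, and let
$f=S(\cdot,w)$. Summation by parts shows that the flux $J(g,f)$ through
a fixed small square around $z$ is a fixed linear combination of the
values of $f$ on $A\setminus\{v_0\}$. On that square $g$ is asymptotic
to a nonzero multiple of $\delta^{j+1/2}(u-z)^{-j-1/2}$, or to $\eps$
times its conjugate. So by \eqref{flux} the flux, divided by
$\delta^{j-1/2}$, tends to a nonzero multiple of the coefficient of
$(u-z)^{j-1/2}$ in $f^+$, or of the conjugate power in~$f^-$. These
$2m$ limits are linearly independent, so the $2m$ combinations form a
basis.

If $q=1-2m$, use instead the black translates of $Q$ and $\eps\bar Q$
centered at $v_1,v_5,\dots,v_{4m-3}$, and their differences of orders
$j=0,\dots,m-1$. Their fluxes against $g=S(b,\cdot)$ are fixed
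combinations of $(gK)(v_0)$ and the values of $g$ on~$A'$. After
division by $\delta^{j+1/2}$ they give the coefficients of order
$j-1/2$ of $g/\delta$. This proves the claim.

Passing from the coordinate $u$ to $\phi(u)$ changes these coefficients
triangularly. In all we extract a nonzero constant times
$\delta|\phi'(z)|$ to the power $m^2\mp m$ if $e=0$, and to the power
$m^2$ if $e=1$. After another triangular change, and extracting
$(2\Im\zeta)^{\pm em}$, the border consists of the functions
\[
p(t)^{\mp e/2}(t-\zeta)^{-j},\quad p(t)^{\mp e/2}(t-\bar\zeta)^{-j}
\qquad(1\le j\le m)
\]
of the other argument. Changing to the basis $t^jp(t)^{\mp q/2}$,
$0\le j<2m$, contributes a resultant of modulus $(2\Im\zeta)^{m^2}$.
Together with \eqref{blv}, these factors make up~$\lambda_q$.

Since $(p(x)^m-p(y)^m)/(x-y)$ has degree less than $2m$ in each
variable, adding multiples of the border turns the kernel into
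$(p(x)/p(y))^{q/2}/(x-y)$. If $q$ is odd and positive, the row of
$\rho$ is $2p(y)^{-1/2}$, which supplies the degree $j=2m$. If $q$ is
odd and negative, that row has only one nonzero entry, which removes
the degree $j=2m-1$. In every case we are left with a
Cauchy--Vandermonde determinant, equal to $\pm\Phi_q$.

The bounds on the entries were obtained above. They hold in a
neighborhood of the crosscuts, where the entries are harmonic on each
parity class, and so the difference quotients are bounded too.
\end{proof}

\subsection{Several nodes}

We now join the nodes along the crosscuts. Gavrylenko and Lisovyy
\cite{GL} build isomonodromic tau functions from local solutions in a
similar way.

If $1_D$ is multiplication by the indicator of $D$, then
$[1_D,K^{-1}]=K^{-1}[K,1_D]K^{-1}$. For $b\in D_i$ and $w\notin D_i$
this is the Cauchy formula
\[
K^{-1}(b,w)=\pm J_{\beta_i}\big(K^{-1}(b,\cdot),K^{-1}(\cdot,w)\big),
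\]
with a fixed sign. Use it for each contraction between different nodes
in the Wick expansion of~$\tau_\delta$. Giving each node its own
independent copy of the variables, we get
\begin{equation}\label{series}
\tau_\delta=\sum_{R\ge0}\frac1{R!}\Big\langle\prod_iO_i^{(i)}\;
{:}\Big(\pm\sum_{i\ne j}\big[J_{\beta_i}(\chi^{(i)},\psi^{(j)})
+J_{\beta_i}(\chi'^{(i)},\psi'^{(j)})\big]\Big)^{R}{:}\Big\rangle ,
\end{equation}
where variables between the colons are not contracted with one another.

Undo \eqref{subst} in each copy. This adds the term
$\pm(s_i\pm s_j)J_{\beta_i}(\chi^{(i)},\psi'^{(j)})$ to the square
bracket. Now expand the $R$th power and the factors
$\exp(c_i\tilde J_i)$. Each summand is a product of $2n$ expectations
of the kind in Lemma~\ref{one}, one red and one blue for each node. The
effect of the colons is to subtract $K^{-1}$ from the entries that join
two crosscut variables.

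Let $\tau(c,s;\zeta)$ be the series obtained by replacing these
expectations with $\pm\Phi_{a_i}$ and $\pm\Phi_{-a_i'}$, with $1/(x-y)$
subtracted from the same entries, and replacing each flux through a
path $\gamma$ with $\frac{\ii}{2\pi}\int_{\hat\gamma}dt$. On
$\hat\gamma_i$ we take the boundary value from the left in the black
argument and from the right in the white argument, which accounts for
the extra sign in~$\tilde J_i$. Define
\begin{equation}\label{F}
F_\Gamma(\zeta)=2^{\ell(\Gamma)}\prod_i(\Im\zeta_i)^{\Delta_i}\,
\Big|\sum_{\Gamma'}M^{-1}_{\Gamma,\Gamma'}\,[\mu_{\Gamma'}]\tau\Big| .
\end{equation}

\begin{lemma}\label{bound}
The $R$th term of \eqref{series}, divided by
$\prod_i\lambda_{a_i}\lambda_{-a_i'}$, is a polynomial in $c,s$ of
degree at most $2R$ that converges to the $R$th term of~$\tau$. For
every $B$, the sum of the absolute values of its coefficients is
$O(R^{-BR})$, uniformly in~$\delta$.
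\end{lemma}

\begin{proof}
Each factor $\tilde J_i$ has a red black variable, which must be
balanced by a red white variable on a crosscut. So the degree in $c$ is
at most $R$, and so is the degree in~$s$. Convergence follows from
Lemma~\ref{one} and \eqref{flux}, because $t^{\kappa-1}$ is integrable.
The number of summands, and the sums along the paths of the factors
removed from the entries in Lemma~\ref{one}, contribute at most~$C^R$.
Hadamard's inequality bounds any subproduct of the $2n$ determinants by
$(CR)^{CR}$.

One of the determinants has size $d\ge R/(2n)$. If it is red, all its
columns belong to crosscut variables. If it is blue, all but at most
one of its rows do. A function on the crosscuts with bounded difference
quotients of each order is within $O(d^{-B'})$ of a fixed space of
dimension $d/3$, for any given~$B'$. For this space we take piecewise
polynomials on each parity class. So for large $d$ the matrix is the
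sum of one of rank at most $d/2$ and one with entries $O(d^{-B'})$. By
multilinearity and Hadamard's inequality, its determinant is at most
$C_{B'}^d\,d^{\,d/2-B'd/2}$. Now take $B'$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}\,(i) and (ii)]
The monomial $\mu_{\Gamma'}$ occurs only in terms with
$R\ge|\Gamma'|/(2n)$. So by Lemmas~\ref{inverse} and~\ref{bound} we may
pass to the limit in \eqref{exact}, with dominated convergence in the
sum over both $\Gamma$ and~$\Gamma'$. Inserting the asymptotics of the
$\lambda_q$, and using $\sum a_i=\sum a_i'$, gives~(i). By Cauchy's
theorem $\tau$ depends only on $\zeta$ and the homotopy classes of the
rays. Part~(i) then shows that $F_\Gamma$ does not depend on the rays.

Up to a constant, $(\Im\zeta)^{q^2/4}\Phi_q$ is a product
$\prod(t-t')^{ee'}$ over pairs of points that carry charges $e,e'$. The
charges are $1$ at each $x_j$, $-1$ at each $y_j$, and $q/2$ at $\zeta$
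and at~$\bar\zeta$, and they add up to zero. So a M\"obius map $g$
multiplies this product by $\prod g'(t)^{-e^2/2}$. The subtracted terms
$1/(x-y)$ transform in the same way. Each variable of integration
occurs in two of the factors, and its two powers $g'(t)^{-1/2}$ cancel
against~$dt$. This proves (ii) for $g$ near the identity, and hence for
all~$g$.
\end{proof}

\subsection{Nodes near the boundary}

To show that $F_\Gamma$ is not identically zero, we slide the nodes
down their rays. In the limit, the $i$th node becomes a boundary node
with $d_i$ chain ends. The last step below is a linear independence
statement for fused Specht polynomials, of the kind proved
in~\cite{LPR}.

\begin{proof}[Proof of Theorem~\ref{main}\,(iii)]
Regard $\zeta_i$ and $\bar\zeta_i$ as independent variables. Each term
of $\tau$ is holomorphic in them, and the estimate of Lemma~\ref{bound}
holds locally uniformly, by the same proof. So the sum in \eqref{F} is
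real-analytic. It suffices to show that it does not vanish identically
when $\zeta_i=u_i+\ii\epsilon$, with $u_1<\dots<u_n$ and vertical rays.

Take the $\hat\beta_i$ to be fixed circles around the~$u_i$, and put
$t=u_i+\ii\epsilon\xi$ on~$\hat\gamma_i$. The series is then
holomorphic and uniformly convergent for $\epsilon$ in a complex disk
about $0$, so we may expand it in $\epsilon$ term by term. In the
coefficient of $c^\nu$, the $\nu_i$ points on $\hat\gamma_i$ carry the
factor
\[
\prod_jp(t_j)^{k_i/2}\prod_{j<j'}(t_j-t_{j'})^2\prod_jdt_j .
\]
This has constant phase, and its integral is a nonzero multiple of
$\epsilon^{\nu_i^2+k_i\nu_i}$. The exponent is strictly increasing
in~$\nu_i$. Let $\nu$ be the vector of~$\Gamma$. By
Lemma~\ref{inverse}, the coefficient of
$\epsilon^{\sum(\nu_i^2+k_i\nu_i)}$ in the sum in \eqref{F} comes only
from diagrams $\Gamma'\succeq\Gamma$ with $\nu'=\nu$.

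At $\epsilon=0$, what is left of the red and blue factors at node $i$
is $\Phi_{a_i+\nu_i}$ and $\Phi_{-a_i'-\nu_i}$ with $p(t)=(t-u_i)^2$.
By Cauchy's determinant formula, these are the Wick expectations, for
the contraction $1/(x-y)$, of $a_i+\nu_i$ red black variables and of
$a_i'+\nu_i$ blue white variables that merge at $u_i$, divided by their
Vandermonde products. The identity \eqref{series} holds for this
contraction as well. Reading it backwards, we find that the leading
coefficient of $[c^\nu]\tau$ is a nonzero multiple of the corresponding
confluent limit of
\[
\det\Big[\frac{s_x-s_y}{x-y}\Big]_{x,y}
=\pm\frac{\det\big[\,1,t,\dots,t^{N-1},\,s_t,s_tt,\dots,s_tt^{N-1}\big]_t}
{\prod_{x,y}(x-y)} .
\]
Here $N=\sum d_i/2$, the index $t$ runs over the $N$ black and $N$
white points, and $s_t=\pm s_i$ at the points of node~$i$. The identity
is Okada's \cite{Oka}, and follows on replacing the powers of $t$ by
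the Lagrange polynomials of the white points. Up to a nonzero factor
that does not involve $s$, the limit is the determinant $W(u,s)$ whose
$i$th block of rows consists of the derivatives of orders
$0,\dots,d_i-1$ of the row on the right, taken at $t=u_i$.

Expand $W$ along its blocks of rows. To get $\prod s_i^{\alpha_i}$ we
must give block $i$ exactly $\alpha_i$ columns from the second half.
The minor of that block is a power of $u_i$ times the Vandermonde
product of the exponents of its columns. Let $l_i$ and $r_i$ be the
numbers of left and right ends of chords of $\Gamma$ in the first $i$
blocks. The degree in $u_1,\dots,u_i$ is at least
\[
\binom{l_i}2+\binom{r_i}2-\sum_{j\le i}\binom{d_j}2 .
\]
Equality holds for all $i$ only when the columns of each half are
handed out in increasing order. Block $i$ then gets the exponents in
$[l_{i-1},l_i)$ and $[r_{i-1},r_i)$. These are distinct, because
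$r_i\le l_{i-1}$ when no chord lies within a block. So this monomial in
$u$ has a nonzero coefficient.

Any other $\Gamma'\succeq\Gamma$ with $\nu'=\nu$ has the same sums
$l_i+r_i$, and a larger difference $h_i=l_i-r_i$ for some~$i$. Its
lower bound at that $i$ is larger, so it does not contribute to this
monomial. Since $M^{-1}_{\Gamma,\Gamma}=\pm1$, the sum in \eqref{F} is
not identically zero.
\end{proof}

\section{Monomers and marked edges}

With a single color the series can be summed. The result is a version,
with image charges, of the Coulomb law that was proved in the bulk by
Ciucu \cite{Ciu} for collinear clusters and by Dub\'edat \cite{D15} for
separated monomers. Put
$X_{ij}=|\zeta_i-\zeta_j|^{1/2}\,|\zeta_i-\bar\zeta_j|^{1/2}$.

\begin{proposition}\label{coulomb}
Suppose each node has shape $(q_i,0)$ or $(0,-q_i)$. The number of
dimer covers of $G$ without the nodes is asymptotic to
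$Z\prod_i|\lambda_{q_i}|\prod_{i<j}X_{ij}^{q_iq_j}$.
\end{proposition}

\begin{proof}
By Lemma~\ref{comb} this number is $Z\,|\langle\prod V_{q_i}\rangle|$.
As in Lemma~\ref{bound},
$\langle\prod V_{q_i}\rangle/\prod\lambda_{q_i}$ tends to the one-color
form of the series~$\tau$. In that series replace $p^{q_i/2}$ by
$(t-\zeta_i)^{e_i}(t-\bar\zeta_i)^{q_i-e_i}$. For integers $e_i$ the
factors are Wick expectations of variables that merge at $\zeta_i$ and
at $\bar\zeta_i$, so the sum is a confluent Cauchy determinant. It
equals $\pm\prod(t-t')^{ee'}$, over the pairs of these charged points
that belong to different nodes. Setting $\zeta_i=\bar\zeta_i$ shows
that the sign does not depend on the~$e_i$. On both sides, each Taylor
coefficient in the differences $\zeta_i-\bar\zeta_i$ is a polynomial in
the~$e_i$. So the identity also holds for $e_i=q_i/2$, first for small
differences and then by analytic continuation.
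\end{proof}

\begin{proof}[Proof of Corollaries~\ref{pairing} and~\ref{loops}]
The superposition in Corollary~\ref{pairing} produces each
configuration whose chains join black to white exactly
$2^{\#\text{loops}}$ times. So the probability of a pairing is a ratio
of two sums of~$Z_\Gamma$. By Proposition~\ref{coulomb} the rescaled
denominator has a positive limit. The factors $|\phi'|$ and $|g'|$ of
Theorem~\ref{main} cancel in the ratio.

For Corollary~\ref{loops}, delete the edges $e_i$ from their loops.
This gives a configuration with $n$ nodes of shape $(1,1)$, for which
$\Delta_i=1/2$. It has no trivial chains, because $\pi$ has no
singletons. Thus $\Pr(\pi)=2^{|\pi|}\sum Z_\Gamma/Z^2$, where $|\pi|$
is the number of parts and the sum is over the types whose chains join
the nodes into these parts. There is at least one such type, so
Theorem~\ref{main} gives all the assertions.
\end{proof}

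In the two smallest cases the limits are elementary. For two edges
$b_1w_1$ and $b_2w_2$, the relevant configurations are the
superpositions of dimer covers of $G\setminus\{b_1,w_2\}$ and
$G\setminus\{b_2,w_1\}$. So the probability that the edges lie on one
loop is asymptotic to
\[
2\,C_1^2C_{-1}^2\,\delta\;
\frac{\big(|\phi'(z_1)\phi'(z_2)|\,\Im\zeta_1\,\Im\zeta_2\big)^{1/2}}
{|\zeta_1-\zeta_2|\,|\zeta_1-\bar\zeta_2|}.
\]

For four monomers, with $1$ and $3$ black, write $Z^{ij\cdots}$ for the
number of dimer covers with the listed monomers removed. Then
$ZZ^{1234}$ counts the pairings $12|34$ and $14|23$, while
$Z^{12}Z^{34}$ counts $12|34$ and $13|24$, and $Z^{14}Z^{23}$ counts
$14|23$ and $13|24$. Therefore
\[
\Pr(12|34)\to\frac12+\frac{X_{14}X_{23}-X_{12}X_{34}}{2\,X_{13}X_{24}} .
\]
When the four points tend to the real line in order, Ptolemy's relation
reduces this to the cross-ratio that Kenyon and Wilson found for
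boundary nodes \cite{KW1}.

We expect that $F_\Gamma$ has no zeros at all, but we have proved its
positivity only outside a null set. Also, although empty nodes can be
added at will to follow the strands more closely, we have not shown
that the chains between interior nodes converge as curves.

\begin{thebibliography}{99}

\bibitem{BC} M.~Basok and D.~Chelkak. Tau-functions \`a la Dub\'edat
and probabilities of cylindrical events for double-dimers and CLE(4).
\emph{J. Eur. Math. Soc.} 23, 2021.

\bibitem{BLV} C.~Bene\v s, G.~F. Lawler, and F.~Viklund. Scaling limit
of the loop-erased random walk Green's function. \emph{Probab. Theory
Related Fields} 166, 2016. arXiv:1402.7345.

\bibitem{Cam} F.~Camia. Conformal covariance of connection
probabilities and fields in 2D critical percolation. \emph{Comm. Pure
Appl. Math.} 77, 2024.

\bibitem{Ciu} M.~Ciucu. The interaction of collinear gaps of arbitrary
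charge in a two dimensional dimer system. arXiv:1202.1188.

\bibitem{D15} J.~Dub\'edat. Dimers and families of Cauchy--Riemann
operators~I. \emph{J. Amer. Math. Soc.} 28, 2015.

\bibitem{D19} J.~Dub\'edat. Double dimers, conformal loop ensembles and
isomonodromic deformations. \emph{J. Eur. Math. Soc.} 21, 2019.

\bibitem{FG} V.~Fock and A.~Goncharov. Moduli spaces of local systems
and higher Teichm\"uller theory. \emph{Publ. Math. IH\'ES} 103, 2006.

\bibitem{For} R.~Forman. Determinants of Laplacians on graphs.
\emph{Topology} 32, 1993.

\bibitem{GL} P.~Gavrylenko and O.~Lisovyy. Fredholm determinant and
Nekrasov sum representations of isomonodromic tau functions.
\emph{Comm. Math. Phys.} 363, 2018.

\bibitem{GJNRS} L.~Grans-Samuelsson, J.~L. Jacobsen, R.~Nivesvivat,
S.~Ribault, and H.~Saleur. From combinatorial maps to correlation
functions in loop models. arXiv:2302.08168.

\bibitem{K00} R.~Kenyon. Conformal invariance of domino tiling.
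\emph{Ann. Probab.} 28, 2000.

\bibitem{K02} R.~Kenyon. The Laplacian and Dirac operators on critical
planar graphs. \emph{Invent. Math.} 150, 2002.

\bibitem{K14} R.~Kenyon. Conformal invariance of loops in the
double-dimer model. \emph{Comm. Math. Phys.} 326, 2014.

\bibitem{KW1} R.~W. Kenyon and D.~B. Wilson. Boundary partitions in
trees and dimers. \emph{Trans. Amer. Math. Soc.} 363, 2011.

\bibitem{KW2} R.~W. Kenyon and D.~B. Wilson. Double-dimer pairings and
skew Young diagrams. \emph{Electron. J. Combin.} 18, P130, 2011.

\bibitem{LPR} A.~Lafay, E.~Peltola, and J.~Roussillon. Fused Specht
polynomials and $c=1$ degenerate conformal blocks. Preprint, 2024.

\bibitem{Li} Z.~Li. Double-dimer loops on isoradial double graphs in
simply and multiply connected domains. arXiv:2612.46565.

\bibitem{Oka} S.~Okada. Applications of minor summation formulas to
rectangular-shaped representations of classical groups.
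\emph{J. Algebra} 205, 1998.

\bibitem{OAI} OpenAI. The curve scaling limit of half-plane double
dimers. Preprint, September 2026, \texttt{github.com/openai/math}.

\end{thebibliography}

\end{document}
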